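\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theoremin}{Theorem}
\newtheorem{corollaryin}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

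\title{K\"ahler Ricci Flow along Toric Contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a finite time singularity of the K\"ahler Ricci flow is of Type~I near every fibre at which the limiting contraction is toric, and that its tangent flow is the toric shrinking soliton attached to that fibre. The dimension, the K\"ahler class and the initial metric are arbitrary. As applications, every K\"ahler Ricci flow on a compact toric manifold is of Type~I, and so is every flow that blows down a smooth centre.
\end{abstract}

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $\omega(t)$, $0\le t<T<\infty$, be a maximal solution of $\partial_t\omega=-\Ric(\omega)$. In this note we ask when the Riemannian curvature satisfies the Type~I bound $|Rm|\le C/(T-t)$, and what the blowup limits are. If $[\omega(0)]$ is a multiple of $c_1(X)$, this bound says that the normalized flow has bounded curvature.

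Chen and Wang \cite{CW} proved the bound on toric Fano surfaces, for torus invariant initial metrics in the canonical class, by excluding the Ricci flat ``deepest bubbles''. They expected the symmetry to be unnecessary. In the canonical class this is now known. After Zhu's work on the invariant case \cite{Zhu}, Tian--Zhu \cite{TZ2} and Dervan--Sz\'ekelyhidi \cite{DSz} obtained convergence from any initial metric on a Fano manifold which carries a soliton. For general classes, all finite time singularities on surfaces are of Type~I, by Conlon--Hallgren--Ma \cite{CHM}, Cifarelli--Conlon--Hallgren--Zhang \cite{CCHZ} and Xu--Zhang \cite{XZ2}. In higher dimensions the bound can fail \cite{LTZ,MT}. It is known under Calabi type symmetry (see \cite{JST,FT}) and for collapsing Fano bundles with K\"ahler Einstein fibres \cite{JS0}, while \cite{CHL,XZ1} study singularities with the bound as a hypothesis. Jian and Song \cite{JS1} recently proved that the \emph{scalar} curvature is always of Type~I.

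By a theorem of Hacon and Xie \cite[Theorem 1.4]{HX}, the limit class $\alpha=[\omega(0)]-2\pi Tc_1(X)$ equals $\pi^*[\omega_Y]$, where $\pi:X\to Y$ is a holomorphic map with connected fibres onto a normal compact K\"ahler space. It is conjectured in \cite{SZ,JS2} that the tangent flow at $x$ is determined by the germ of $\pi$ over $\pi(x)$. We prove this, together with the curvature bound, when the germ is toric.

A \emph{toric Fano fibration} is the toric manifold $S$ of a possibly unbounded Delzant polyhedron
\[
Q=\{u\in\R^n:\ \langle v_a,u\rangle\ge-1,\ a\in I\},
\]
where the $v_a$ are the primitive facet normals. It is projective over the affine variety $\operatorname{Spec}\C[S]$, and $-K_S$ is ample. Its \emph{central fibre} $\Phi$ is the common zero set of the nonconstant monomials in $\C[S]$; it is compact and connected. We say that $\pi$ is \emph{toric at $y$ with model $S$} if a neighbourhood of $\pi^{-1}(y)$ is biholomorphic to a neighbourhood of $\Phi$, with $\pi^{-1}(y)$ corresponding to $\Phi$. A \emph{shrinker} will mean a complete gradient shrinking K\"ahler Ricci soliton with bounded curvature.

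\begin{theoremin}\label{main}
Suppose $\pi$ is toric at $y$ with model $S$. Then for any initial metric there is a neighbourhood $U$ of $y$ with the following properties.
\begin{enumerate}
\item $|Rm|\le C/(T-t)$ on $\pi^{-1}(U)\times[0,T)$.
\item For $x\in\pi^{-1}(y)$ and $t_i\to T$, a subsequence of $(X,(T-t_i)^{-1}\omega(t_i),J,x)$ converges smoothly, in the pointed Cheeger--Gromov sense, to the unique toric shrinker on $S$.
\item Every such limit with moving base points $x_i\in\pi^{-1}(U)$ belongs to a finite set of toric shrinkers which depends only on $S$.
\end{enumerate}
\end{theoremin}

\begin{corollaryin}\label{cor}
The flow is of Type~I, for every initial metric, in each of the following cases.
\begin{enumerate}
\item $X$ is a toric manifold, and the K\"ahler class is arbitrary.
\item $Y$ is smooth and $\pi$ is the blowup of a submanifold of codimension $k$. The tangent flow along the exceptional divisor is the product of $\C^{n-k}$ with the shrinker of Feldman--Ilmanen--Knopf \cite{FIK} on the blowup of $\C^k$.
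\item $\pi$ is a holomorphic fibre bundle whose fibre is a toric Fano manifold.
\end{enumerate}
\end{corollaryin}

The proof has three ingredients. The first is a rigidity theorem under a curvature bound. Its terms are defined in section 3.

\begin{theoremin}\label{rigid}
Let $S$ be a toric shrinker.
\begin{enumerate}
\item If shrinkers $Z_i$ with uniformly bounded curvature, based at minima of their potentials, converge smoothly to $S$, then $Z_i\cong S$ for large $i$.
\item An exact ancient Type~I flow, all of whose blowdowns are $S$, is the flow of $S$.
\end{enumerate}
\end{theoremin}

The second is the exclusion of deepest bubbles for invariant flows in all dimensions. It follows the idea of \cite{CW,CLW} and uses the scalar curvature bound of \cite{JS1}. It produces the models.

\begin{theoremin}\label{models}
Every toric Fano fibration carries a toric shrinker with bounded curvature, which is a tangent flow of an invariant flow on a compact toric manifold.
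\end{theoremin}

The existence of a complete soliton on $S$ is due to Collins--Huang--Tong--Xu \cite{CHTX}, by real Monge--Amp\`ere methods. What we need in addition is the curvature bound and the description of the limits at infinity.

The third ingredient is a sharp lower bound for the entropy of an arbitrary flow at a toric fibre. With it we remove the symmetry by deforming the initial metric. This scheme is that of Tian and Zhu \cite{TZ2}. For Fano manifolds the entropy bound goes back to \cite{TZZZ,DSz,CSW}, and its value here is the weighted volume of Sun and Zhang \cite{SZ}. We also borrow the three annulus argument as used in \cite{DS}, the use of linear heat equations to propagate symmetry as in \cite{Br}, the rigidity of toric Fano manifolds \cite{BB}, and degeneration to monomials as in \cite{BJ}.

Section 2 fixes notation and lists the results we quote. Theorems \ref{rigid} and \ref{models} are proved in sections 3 and 4. Section 5 contains a pseudolocality theorem and section 6 the entropy bound. Theorem \ref{main} and Corollary \ref{cor} are proved in section 7.

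\section{Setup of Notations}

We use $g=2\omega(\cdot,J\cdot)$, so that $\partial_tg=-2\Ric$ and $\Delta=\tr_\omega\ddb$. We put $\Box=\partial_t-\Delta$, $\tau=T-t$ and $\omega_\tau=\omega(T-\tau)$; for limit flows $T=0$. Balls of $\omega_\tau$ are written $B_\tau(x,r)$, and $X_U=\pi^{-1}(U)$. By \cite{TZh}, any K\"ahler metric in $\alpha+2\pi\tau_0c_1(X)$ generates a flow for $0<\tau\le\tau_0$. We call it a flow \emph{with limit class $\alpha$}.

Let $\bd$ metrize the smooth pointed convergence of complete K\"ahler flows over the interval $[1,2]$, complex structures included. We write $\bX(x,\tau)$ for the pointed flow $(X,(\tau^{-1}\omega_{s\tau})_{1\le s\le2},x)$.

\medskip\noindent\textbf{(A) Basic estimates.} Let $\theta=\pi^*\omega_Y$ and $\hat\omega_\tau=\theta+\frac\tau T(\omega(0)-\theta)$. The maximum principle gives (see \cite[Proposition 2.1]{JS1})
\[
\omega_\tau=\hat\omega_\tau+\ddb\varphi,\qquad|\varphi|\le C,\qquad\theta\le C\omega_\tau,\qquad R\ge-C,\qquad\omega_\tau^n\le C\omega(0)^n.
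\]
The constants are uniform over a compact family of initial metrics in one class. We also use \cite[Theorem 1.1]{JS1}: on a compact K\"ahler manifold, $|R|\le C/\tau$.

\medskip\noindent\textbf{(B) Persistence of convergence.} Suppose that compact flows on a time interval $[a,b]$ converge smoothly at time $a$, in the pointed sense, to the initial metric of a complete flow with bounded curvature on $[a,b]$. Then they converge to that flow on $[a,b]$. This follows from pseudolocality \cite{P,Ch} and uniqueness \cite{CZ}.

\medskip\noindent\textbf{(C) Heat kernels.} Fix a compact family of flows with limit class $\alpha$. A \emph{kernel at $x$} is a limit $d\nu_\tau=(4\pi\tau)^{-n}e^{-f}dV$ of conjugate heat kernels based at $(x,\tau_k)$, $\tau_k\to0$, for a convergent sequence of flows in the family. Kernels exist, and limits of kernels at $x$ are kernels at $x$. We quote the following from Perelman \cite{P} and Bamler \cite{B1,B2,B3}.
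\begin{itemize}
\item[(C1)] The Nash entropy $\cN(\tau)=\int f\,d\nu_\tau-n$ is bounded, nonpositive, and nonincreasing in $\tau$. We put $W(\nu)=\lim_{\tau\to0}\cN(\tau)$.
\item[(C2)] The heat kernel between times $t<t'$ is at most $C(t'-t)^{-n}$, so $f\ge-C$. For each neighbourhood $U$ of $\pi(x)$, we have $f\ge c/\tau-C$ outside $X_U$. (This is the Gaussian bound \cite[Theorem 7.2]{B1} combined with $\theta\le C\omega_\tau$, which makes $\pi$ Lipschitz and gives $\pi_*\nu_\tau\to\delta_{\pi(x)}$.)
\item[(C3)] $\Box(\tau f)\ge-n$. This is Perelman's Harnack inequality.
\item[(C4)] Suppose $\tau_i\to0$ and $\cN_i(\lambda\tau_i)\to W$ for every $\lambda>0$, where the flows and kernels may vary with $i$. Then the rescalings by $\tau_i$ subconverge to a metric soliton \cite[Theorem 2.18]{B3}. Its time slices are rescalings of one space, the completion of its regular part. The regular part has full measure and contains the points near which the approximating curvatures stay bounded. On it $g,J,f$ converge smoothly, and
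\[
\Ric+\ddb f=\omega/\tau,\qquad\tau(R+\partial_tf)=f-W .
\]
If the limit is a shrinker, $W$ is its entropy.
\item[(C5)] Suppose $|Rm|\le C/\tau$ on $B_\tau(x,\sqrt\tau)\times[\tau,2\tau]$ for all $\tau\le\tau_1$, and $\nu$ is a limit of conjugate heat kernels of this one flow. Then $\int d_\tau(x,\cdot)\,d\nu_\tau\le C'\sqrt\tau$ for $\tau\le\tau_1$, with $C'=C'(n,C)$ \cite[Section 9]{B1}.
\end{itemize}

\noindent\textbf{(D) Toric shrinkers.} We normalize a shrinker by $\Ric+\ddb f=\omega$ and $\int d\nu=1$, where $d\nu=(4\pi)^{-n}e^{-f}dV$. Then $R+|\nabla f|^2=f-W$, the function $f$ grows quadratically, and $b_1=0$. We identify a shrinker with its flow.

A shrinker is \emph{toric} if a compact $n$-torus, with Lie algebra $\ft$, acts effectively by holomorphic isometries. We then take $f$ invariant, so $J\nabla f\in\ft$. The action complexifies, because the fields in $J\ft$ commute with the flow of $-\nabla f$, which carries every point into a fixed compact set. By Cifarelli \cite{Ci}, and Tian--Zhu \cite{TZ1} in the compact case, the shrinker is equivariantly biholomorphic to a toric Fano fibration $S$ and is \emph{determined by $Q$ up to isomorphism}. The moment map $\mu$ with $\Delta_f\mu=-\mu$ has image $Q$, and $f=\langle\xi,\mu\rangle+n+W$ for some $\xi\in\ft$. Since $\int\mu\,d\nu=0$, the Duistermaat--Heckman formula gives
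\begin{equation}\label{wvol}
\int_Qu\,e^{-\langle\xi,u\rangle}du=0,\qquad W(S)=\log\int_Qe^{-\langle\xi,u\rangle}du-n .
\end{equation}
We write $D_a$ for the toric divisors and $V_a$ for the generator of the circle fixing $D_a$. Since $T^{1,0}=\Omega^{n-1}\otimes K_S^{-1}$, the vanishing theorems of Demazure and Bott (see \cite{Fuj} for the relative version) give
\begin{equation}\label{bott}
H^1(S,\mathcal O)=0,\qquad H^1(S,T^{1,0})=0 .
\end{equation}
By relative GAGA and Cartan's Theorem B, this also holds for Dolbeault cohomology.

\section{Rigidity of Toric Shrinkers if Curvature is of Type I}

In this section we prove Theorem \ref{rigid}. An \emph{ancient Type~I flow} is a complete K\"ahler Ricci flow, defined for all $\tau$ larger than some constant, with $|Rm|\le C/\tau$ and injectivity radius at least $c\sqrt\tau$. It is \emph{exact} if the closed form $\omega_\tau-\tau\Ric$ has zero periods. Shrinkers are exact. A \emph{blowdown} is a limit of $(M,\lambda^{-1}\omega_{\lambda\tau},p)$ as $\lambda\to\infty$. It is a shrinker, with base point at bounded distance from a minimum of $f$, and any fixed conjugate heat kernel converges to its measure $\nu$ \cite{Na,B3}.

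Both parts of the theorem will be reduced to the following situation.
\begin{itemize}
\item[$(\dagger)$] $M_i$ are ancient Type~I flows on $\tau\ge1$ with uniform constants. Each carries a measure $\nu_i$, which is a soliton measure or a conjugate heat kernel based at a time $\tau\in(0,1)$. For every sequence $\lambda_i\ge1$, the rescalings of $(M_i,\nu_i)$ by $\lambda_i$ subconverge to $(S,\nu)$.
\end{itemize}

Let $E$ be one of the bundles $\Lambda^k_\C$, $\Lambda^{p,q}$, $\Lambda^{0,q}\otimes T^{1,0}$. Consider the equation $\partial_t\eta=-\Delta_{\db}\eta$ for sections of $E$. It commutes with $\db$, and on forms also with $\partial$. Let $\|\eta\|_\tau$ be the $L^2(\nu_\tau)$ norm, measured with the metric $\omega_\tau/\tau$.

We have $\Box|\eta|\le C|\eta|/\tau$. Thus, by hypercontractivity \cite[Theorem 12.1]{B1}, a bound on $\|\eta\|_{2\tau}$ bounds $\eta$ in $L^3(\nu_\tau)$. It also bounds $\eta$ locally in $C^\infty$ at later times and, by the energy identity, it bounds $\|\db\eta\|_\tau$ and (for forms) $\|\partial\eta\|_\tau$. In particular, along $(\dagger)$, solutions with $\|\eta\|_{2\tau}$ bounded subconverge, and $\|\eta\|_\tau$ passes to the limit.

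On $S$, pulling back by the flow of $\nabla f$ makes the equation autonomous. Its generator $\mathcal L$ is $-\Delta_f$ plus a bounded Hermitian endomorphism. So $\mathcal L$ is self-adjoint on $L^2(\nu)$ with discrete spectrum $\{\lambda_k\}$, and every solution has
\begin{equation}\label{expand}
\|\eta\|_\tau^2=\sum|c_k|^2\tau^{2\lambda_k}.
\end{equation}
Eigensections grow polynomially, by comparison with a large power of $f$.

Put $\lambda_E=1$ for forms and $\lambda_E=0$ for $T^{1,0}$-valued forms. Choose $\gamma>0$ so that no eigenvalue lies in $(\lambda_E,\lambda_E+3\gamma)$, for any $E$. Let $\cA(E)$ be the space of ancient solutions with $\|\eta\|_\tau=O(\tau^{\lambda_E+\gamma})$ as $\tau\to\infty$. We abbreviate these spaces as $\cA^k$, $\cA^{p,q}$ and $\cA^{0,q}(T)$. The operators above act on them. On $S$, the space $\cA(E)$ is the sum of the eigenspaces with $\lambda_k\le\lambda_E$.

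\begin{lemma}\label{spec}
Assume $(\dagger)$. For large $i$, the space $\cA(E)$ has the same dimension on $M_i$ as on $S$, and suitable bases subconverge smoothly.
\end{lemma}

\begin{proof}
Let $\lambda$ be $\lambda_E+\gamma$ or $\lambda_E+2\gamma$. We claim that for large $i$, every $\tau\ge2$ and every nonzero solution,
\begin{equation}\label{three}
\|\eta\|_{2\tau}\le2^\lambda\|\eta\|_\tau\quad\Longrightarrow\quad\|\eta\|_\tau<2^\lambda\|\eta\|_{\tau/2}.
\end{equation}
Otherwise we rescale to $\tau=1$, normalize $\|\eta\|_1=1$, and pass to a limit on $S$. By \eqref{expand} the limit has $\sum|c_k|^2=1$ and $\sum|c_k|^2(4^{\lambda_k-\lambda}+4^{\lambda-\lambda_k})\le2$. This is impossible, as $\lambda$ is not an eigenvalue.

Take $\lambda=\lambda_E+2\gamma$ and $\eta\in\cA(E)$ on $M_i$. If $\|\eta\|_{2\tau}>2^\lambda\|\eta\|_\tau$ for one $\tau\geq 1$, then by \eqref{three} the same holds at every $2^k\tau$, contrary to the growth of $\eta$. So $\|\eta\|_{2\tau}\le2^\lambda\|\eta\|_\tau$ always. Hence families orthonormal at $\tau=2$ subconverge to orthonormal families in $\cA(E)$ on $S$. This bounds the dimension from above.

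Now take $\lambda=\lambda_E+\gamma$. At time $\tau=2^k$, cut off the elements of $\cA(E)$ on $S$ outside a large ball, transplant them to the rescaled $M_i$, and solve the equation forward. For $i$ large, independently of $k$, this gives a space of solutions of the right dimension on which $\|\eta\|_{2^k}\le2^\lambda\|\eta\|_{2^{k-1}}$. By \eqref{three} the same inequality holds at all smaller dyadic scales. Choose a basis orthonormal at $\tau=2$ and let $k\to\infty$ with $i$ fixed. The limit is an orthonormal family in $\cA(E)$ on $M_i$.
\end{proof}

Let $\cH\subset\cA^0$ consist of the functions $\phi$ for which $\nabla^{1,0}\phi$ is holomorphic. A direct computation shows that $\nabla^{1,0}$ maps $\cA^0$ to $\cA^{0,0}(T)$, and that contraction with $\omega$ identifies $\cA^{0,0}(T)$ with $\cA^{0,1}$. A holomorphic element of $\cA^{0,0}(T)$ is independent of time.

\begin{lemma}\label{exact}
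On $S$ we have $\cA^0=\cH+\overline\cH$, and the following complexes are exact in the middle:
\begin{gather*}
\cA^{0,0}(T)\xrightarrow{\db}\cA^{0,1}(T)\xrightarrow{\db}\cA^{0,2}(T),\qquad
\cA^0\xrightarrow{\db}\cA^{0,1}\xrightarrow{\db}\cA^{0,2},\\
\cA^0\xrightarrow{\partial\db}\cA^{1,1}\xrightarrow{(d,\ \mathrm{periods})}\cA^3\oplus\C^{b_2(S)}.
\end{gather*}
Under $(\dagger)$ the same holds on $M_i$ for large $i$, the periods being taken over transplanted cycles. Moreover $\dim(\cH\cap\overline\cH)$ is the same on $M_i$ as on $S$.
\end{lemma}

\begin{proof}
On functions, $\mathcal L$ is the average of $\db_f^*\db$ and its conjugate, and these two operators commute. If $\db_f^*\db\phi=\kappa\phi$, Futaki's Bochner formula \cite{Fut} gives
\[
\int|\db\nabla^{1,0}\phi|^2d\nu=(\kappa-1)\int|\db\phi|^2d\nu .
\]
So $\kappa\le1$ forces $\nabla^{1,0}\phi$ to be holomorphic. For a joint eigenfunction in $\cA^0$, one of the two eigenvalues is at most $1$. Hence $\cA^0=\cH+\overline\cH$.

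Let $\eta$ be a $\db$-closed element of $\cA^{0,1}$ or $\cA^{0,1}(T)$. We may assume it is a weight vector for the torus generated by $J\nabla f$. By \eqref{bott}, $\eta=\db\beta$, and by averaging we may take $\beta$ of the same weight. Then the Lie derivative satisfies
\[
L_{\nabla f}\beta=c\beta+2\,\iota_{(\nabla f)^{0,1}}\eta
\]
for a constant $c$. Outside a compact set $f$ grows exponentially along $\nabla f$, and $\nabla^2f$ is bounded. So this ordinary differential equation shows that $\beta$ grows polynomially, and $\beta\in L^2(\nu)$. As $\db$ commutes with the spectral projections of $\mathcal L$, we can project $\beta$ into $\cA$.

A closed $\eta\in\cA^{1,1}$ with zero periods equals $d\beta$. After changing $\beta$ by an exact form, $\iota_{\nabla f}\beta=0$ outside a compact set, and there $L_{\nabla f}\beta=\iota_{\nabla f}\eta$. As before we may take $\beta\in\cA^1$. The second complex, applied to $\beta^{0,1}$ and $\overline{\beta^{1,0}}$, gives $\eta\in\partial\db\cA^0$.

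By Lemma \ref{spec}, the complexes on $M_i$ converge to those on $S$. Rank is lower semicontinuous. So for large $i$ they are exact, and their maps have the same ranks as on $S$. Exactness of the second complex gives an exact sequence
\[
0\to\ker\db|_{\cA^0}\to\cH\to\ker\db|_{\cA^{0,0}(T)}\to0 .
\]
Therefore $\cH$ has the same dimension on $M_i$ as on $S$, and it converges. The remaining claims follow by linear algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
(1) The $Z_i$, with their soliton measures, satisfy $(\dagger)$. Let $\fk$ denote the Lie algebra of holomorphic Killing fields. If $V\in\fk(S)$, then $V(f)$ has zero Hessian. It follows that $V$ is the sum of a parallel field and a field commuting with $\nabla f$. Their potentials are, up to constants, eigenfunctions with eigenvalues $\frac12$ and $1$. So on $S$ the real elements of $\cH\cap\overline\cH$ are exactly the potentials of $\fk(S)$. Lemma \ref{exact} now gives $\dim\fk(Z_i)\ge\dim\fk(S)$. Limits of Killing fields are Killing, so $\fk(Z_i)\to\fk(S)$.

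Choose a fixed point $p$ of the torus, and $V\in\ft$ whose weights at $p$ are distinct and nonzero. Take $V_i\in\fk(Z_i)$ converging to $V$. It has a zero $p_i\to p$. Taking $1$-jets at $p_i$ embeds $\fk(Z_i)$ in $\C^n\oplus\mathfrak u(n)$, and turns $\operatorname{ad}V_i$ into the action of $\nabla V_i(p_i)$. The only small eigenvalue of this action is $0$, and its eigenspace is a Cartan subalgebra of $\mathfrak u(n)$. On the other hand $\operatorname{ad}V$ has an $n$-dimensional kernel, so $\operatorname{ad}V_i$ has at least $n$ small eigenvalues. Hence $\fk(Z_i)$ contains this Cartan subalgebra.

Thus $Z_i$ is toric, and the torus actions converge. Fixed points are critical points of the invariant potential, so they lie in $\{f-W\le\sup R\}$, at bounded distance from $p_i$. Consequently $Z_i$ and $S$ have the same fixed points with the same weights for large $i$. They therefore have the same polyhedron, and $Z_i\cong S$ by (D).

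(2) Rescalings of $M$ by $\lambda_i\to\infty$ satisfy $(\dagger)$. Replace $M$ by one of them for which Lemma \ref{exact} holds. Since $\Ric$ solves the heat equation for forms and $\omega$ is harmonic, $\omega_\tau-\tau\Ric$ lies in $\cA^{1,1}$. It is closed with zero periods. By Lemma \ref{exact} it equals $\ddb\operatorname{Re}\phi$ for some $\phi\in\cH$. The real holomorphic field $V=\operatorname{Re}\nabla^{1,0}\phi$ is independent of time, and
\[
L_V\omega_\tau=\omega_\tau-\tau\Ric .
\]
Since $L_Vg$ is bounded, $V$ is complete. Integrating, $\omega_\tau/\tau=\Psi_\tau^*\omega_1$ for $\tau\ge1$, where $\Psi_\tau$ is the flow of $-V$ for time $\log\tau$.

The Type~I distance distortion estimate gives $d_1(\Psi_4p,\Psi_4q)\le\frac12d_1(p,q)+C$. So the orbits of $\Psi_4$ are bounded. The blowdown along $\tau=4^k$ is therefore $(M,\omega_1)$ itself, and $(M,\omega_1)\cong S$. By self-similarity for $\tau\ge1$, and uniqueness \cite{CZ} for $\tau\le1$, $M$ is the flow of $S$.
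\end{proof}

\section{Deepest Bubbles of Invariant Flows}

In this section we fix a toric Fano fibration $S$ and prove Theorem \ref{models}. We first make $S$ part of a global contraction.

\begin{lemma}\label{compactify}
There are a projective toric manifold $X'$ and a toric contraction $\pi':X'\to Y'$, with $Y'$ projective and $-K_{X'}$ relatively ample, such that $S\to\operatorname{Spec}\C[S]$ is the restriction of $\pi'$ over an affine chart.
\end{lemma}

\begin{proof}
If $S$ is compact, take $X'=S$. Otherwise let $\sigma$ be the support of the fan of $S$ modulo its largest linear subspace. Choose a lattice vector $e$ in the interior of $\sigma$. The normal fan of $\{u\in\sigma^\vee:\langle u,e\rangle\le1\}$ is projective and contains $\sigma$. Each of its cones has the form $\rho+\kappa$, where $\rho$ is a face of $\sigma$, and $\kappa$ is spanned by rays outside $\sigma$ whose primitive generators $k_l$ are independent modulo the span of $\rho$. Call the index of $\sum\Z k_l$ in its saturation, modulo the span of $\rho$, the multiplicity of the cone.

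Among the cones of multiplicity greater than one, choose one with $\dim\rho$ maximal, and then with maximal multiplicity. It contains a primitive lattice vector $v=\sum t_lk_l+v_\rho$, where $0\le t_l<1$ are not all zero and $v_\rho$ is in the relative interior of $\rho$. Subdivide the fan at $v$. This preserves projectivity, the cone $\sigma$, and the form of the cones. A cone which contains $v$ has multiplicity greater than one, so its face of $\sigma$ is $\rho$, by maximality. Each new cone has either a smaller face of $\sigma$, or the face $\rho$ and a smaller multiplicity. After finitely many steps all multiplicities are one. This fan defines $Y'$.

Lift the new generators to the lattice of $S$. Over $\rho+\kappa$, take the sums of the lifted $\kappa$ with the cones of $S$ lying over $\rho$. These form a smooth complete fan, which defines $X'$. Over each affine chart, $\pi'$ is the product of a restriction of $S\to\operatorname{Spec}\C[S]$ with an identity map. So $-K_{X'}$ is relatively ample.
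\end{proof}

Let $\alpha'$ be the pullback of an ample class on $Y'$. For small $\tau$ the class $\alpha'+2\pi\tau c_1(X')$ is K\"ahler. Fix a torus invariant flow $\omega'_\tau$ with limit class $\alpha'$.

Suppose rescalings of this flow converge smoothly on a connected manifold $M$, possibly incomplete. Normalize $\ft$ by $1$-jets at a base point. Along a subsequence, $\ft$ converges to an $n$-dimensional abelian algebra $\fa$ of holomorphic Killing fields on $M$, with isotropic orbits.

\begin{lemma}\label{torus}
\begin{enumerate}
\item Suppose $M=M'\times\C^j$, that $\fa$ preserves this splitting, and that its projection to $M'$ generates a relatively compact group whose action is Hamiltonian. Then $\fa$ contains the Lie algebra of a torus of dimension $n-j$ acting effectively on $M'$.
\item An element of $\fa$ fixes a hypersurface and rotates its normal bundle at unit speed if and only if it is a subsequential limit of some $V_a$, with $D_a$ meeting a fixed compact subset of $M$.
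\item If the generators of a subtorus converge to complete fields, the limit action is effective.
\end{enumerate}
\end{lemma}

\begin{proof}
An abelian algebra of Killing fields is injective at any point $q$ of maximal rank. Indeed, if $V(q)=0$, then the skew map $\nabla V(q)$ kills the tangent space of the orbit and also takes values in it, so it vanishes. Hence, if the orbits are isotropic, the dimension of the algebra is at most the complex dimension of the manifold.

(1) A Hamiltonian torus has isotropic orbits. So both projections of $\fa$ are isotropic, and their dimensions are at most $n-j$ and $j$. Thus $\fa$ is their direct sum, and the first generates a closed subgroup.

(2) If $D_a$ meets a fixed compact set, the $1$-jet of $V_a$ there is a unit rotation, so $V_a$ subconverges to a field of the stated kind. Conversely, let $V\in\fa$ fix a hypersurface $H$. By the first paragraph applied to $H$, the isotropy algebra at a generic $q\in H$ is $\R V$. The wedge product of the $(1,0)$ parts of a normalized basis of $\ft$ is an anticanonical section with divisor $\sum D_a$. Its limit is nonzero and vanishes on $H$. By Hurwitz's theorem some $D_a$ passes through points tending to $q$. Then $V_a\to V$.

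(3) A nontrivial kernel contains a nontrivial element of finite order. In the approximating manifolds this element is $C^1$ close to the identity on a ball. So it has a fixed point, at which its differential is the identity. It then acts trivially on $X'$, which is false.
\end{proof}

\begin{proposition}\label{typeI}
The flow $\omega'_\tau$ is of Type~I.
\end{proposition}

\begin{proof}
Suppose not. Choose $(x_i,\tau_i)$ at which $\tau|Rm|$ attains its maximum over $\{\tau\ge\tau_i\}$, with these maxima tending to infinity, and rescale by $|Rm|(x_i,\tau_i)$. By $|R|\le C/\tau$ and Perelman's noncollapsing theorem, the limit is a nonflat Ricci flat K\"ahler manifold with Euclidean volume growth. This is a deepest bubble.

Its tangent cones at infinity are not Euclidean. Among their non-Euclidean iterated tangent cones, choose one with the largest Euclidean factor. By Cheeger--Colding--Tian \cite{CCT} it is $\C^j\times C(L)$, where $C(L)$ is a Ricci flat K\"ahler cone of dimension $d\ge2$, with smooth connected link. By a diagonal argument it is a pointed limit of $(X',r_i^{-2}\omega'_{\tau_i})$ with $r_i^2/\tau_i\to0$. The convergence is smooth away from $\C^j\times\{\text{vertex}\}$.

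The flows of $\fa$ are limits of isometries, so they preserve the singular set and hence the splitting. By Lemma \ref{torus}(1), $C(L)$ is a toric K\"ahler cone. Its moment image is a strictly convex polyhedral cone \cite{Le}, with $p\ge d$ facets. By Lemma \ref{torus}(2), the circles of these facets are limits of $V_{a_1},\dots,V_{a_p}$, for distinct indices. Let $\ell_a\ge0$ be the Hamiltonian of $V_a$ which vanishes on $D_a$. At a base point in the regular part, $\ell_{a_k}=O(r_i^2)$ for every $k$.

We claim that the divisors $D_{a_k}$ have a common point. The minimum of $\sum_k\ell_{a_k}$ on $X'$ is attained at a torus fixed point. At each fixed point this sum is a nonnegative affine function of $\tau$. If the divisors had no common point, each of these functions would be positive for $\tau>0$, hence at least $c\tau$. This contradicts $r_i^2/\tau_i\to0$.

So the $v_{a_k}$ are part of a lattice basis and generate a $p$-dimensional subtorus. It acts effectively on $C(L)$, by Lemma \ref{torus}(3). Therefore $p=d$, and the facet normals of $C(L)$ form a lattice basis.

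Let $\ell_1,\dots,\ell_d$ be the corresponding Hamiltonians on $C(L)$. Since $\Ric=0$, each $\Delta\ell_k$ is constant, and its value on the divisor is $1$. We have $r^2/4=\sum\xi_k\ell_k$ with $\xi_k>0$, and $\Delta(r^2/4)=d$ gives $\sum\xi_k=d$. As in \cite{MSY}, the volume density of the cone is
\[
(4\pi)^{-d}\int_{C(L)}e^{-r^2/4}dV=\prod_k\xi_k^{-1}\ge1 .
\]
By Bishop's theorem $C(L)$ is Euclidean, a contradiction.
\end{proof}

Let $\cK$ be the set of all limits of $\bX'(x_i,\tau_i)$ with $\tau_i\to0$. It is compact, and it depends only on choices made from $S$. We regard its elements as flows for all $\tau>0$, and we also write $Z\in\cK$ for the unpointed flows.

\begin{proposition}\label{finite}
Up to base points, $\cK$ is a finite set of toric shrinkers.
\end{proposition}

\begin{proof}
Each $M\in\cK$ is an ancient Type~I flow. It is exact, because by (A) a cycle in $M$ comes from cycles whose images in $Y'$ have small diameter, and $\alpha'$ vanishes on these. The blowdowns of $M$ also belong to $\cK$.

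Let $Z\in\cK$ be a shrinker. Write $Z=Z'\times\C^j$, where $Z'$ has no parallel vector field. Killing fields preserve this splitting. Those of $Z'$ preserve its proper potential, since the derivative of the potential along them has zero Hessian. By Lemma \ref{torus}(1), $Z$ is toric. The shrinkers in $\cK$, based at minima of $f$, form a compact set, which is discrete by Theorem \ref{rigid}(1). So there are finitely many.

The set of pointed blowdowns of $M\in\cK$ is connected. Hence they are all the same shrinker, and Theorem \ref{rigid}(2) applies.
\end{proof}

To identify the limit at a point $x\in\Phi$, choose a connected compact curve $\Gamma\subset\Phi$ which contains $x$ and all compact invariant curves of $S$. If $\Phi$ is a point, let $\Gamma=\Phi$. The components of $\Gamma$ span $H_2(S,\R)$, and $\Gamma$ meets every $D_a$, $a\in I$. Write $S=S_0\times\C^j$ as a toric manifold, with $j$ maximal. Let $\Phi_0$ be the central fibre of $S_0$, and put $\Sigma=\Phi_0\times\C^j$.

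The next lemma applies to any $\pi:X\to Y$ which is toric at $y$ with model $S$. From now on $U$ is a small neighbourhood of $y$, such that $\omega_Y$ has a potential near $\overline U$ and a neighbourhood of $\overline{X_U}$ is identified with an open subset of $S$.

\begin{lemma}\label{curve}
Suppose that flows with limit class $\alpha$, rescaled at $(x,\tau_i)$, converge smoothly to $(Z,p)$ with $Z\in\cK$, and that the rescaled balls of any fixed radius eventually lie in $X_U$. Then $\Gamma$ stays at bounded rescaled distance from $x$. If $Z$ is biholomorphic to $S$, then $p\in\Sigma$.
\end{lemma}

\begin{proof}
The rescaled area of $\Gamma$ is the constant $2\pi c_1\cdot\Gamma$. The first claim follows from connectedness and the monotonicity formula.

The components of $\Gamma$ subconverge to cycles supported on a connected compact curve $\Gamma_\infty\ni p$. The approximating embeddings into $X_U\subset S$ map the classes of these cycles onto a spanning set of $H_2(S,\R)$. If $Z=S$, the components of $\Gamma_\infty$ therefore span $H_2(S,\R)$. Suppose $p\notin\Sigma$. Then some nonconstant monomial on $S_0$ is a nonzero constant on $\Gamma_\infty$. A component $D_a$ of its divisor misses $\Gamma_\infty$, so $[D_a]=0$ in $H^2(S,\R)$. This means that some linear form is $1$ on $v_a$ and $0$ on all other normals. Then $S_0$ splits off a factor $\C$, contrary to the choice of $j$.
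\end{proof}

\begin{proof}[Proof of Theorem \ref{models}]
Let $x\in\Phi\subset X'$, and let $Z\in\cK$ be a limit of $\bX'(x,\tau_i)$. By Lemma \ref{curve}, the divisors $D_a$ with $a\in I$ stay at bounded rescaled distance from $x$. The other toric divisors of $X'$ have images in $Y'$ which miss $\pi'(x)$, so by (A) they go to infinity. The $V_a$, $a\in I$, generate the whole torus. By Lemma \ref{torus}, this torus acts effectively on $Z$, and the facet normals of $Z$ are exactly the $v_a$, $a\in I$. By (D), $Z$ is a toric shrinker with polyhedron $Q$.
\end{proof}

We now write $S$ also for this shrinker. By uniqueness it is the product of the shrinker on $S_0$ with flat $\C^j$. So
\[
\cC=\{(S,p):p\in\Sigma\}\subset\cK
\]
is compact. It is preserved by the flow of $\nabla f$. We have shown that
\begin{equation}\label{sym}
\bd(\bX'(x,\tau),\cC)\to0\quad\text{as }\tau\to0,\qquad\text{for every }x\in\Phi .
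\end{equation}

\section{Pseudolocality near Toric Shrinkers}

In this section $\pi:X\to Y$ is toric at $y$ with model $S$, and we consider arbitrary flows with limit class $\alpha$. Call $(x,\tau)$ \emph{$\ep$-good} if $\bd(\bX(x,\tau),\cK)<\ep$. For small $\ep$ this gives uniform bounds on the rescaled geometry of a parabolic neighbourhood.

\begin{lemma}\label{gap}
There is $\ep_0>0$ such that an exact complete ancient flow, with $\bd(\cdot,\cK)\le\ep_0$ at all of its points, belongs to $\cK$.
\end{lemma}

\begin{proof}
First consider shrinkers. A sequence of counterexamples with $\ep_0\to0$, based at minima of $f$, would converge to a member of $\cK$. This contradicts Theorem \ref{rigid}(1). For a general flow, all blowdowns therefore lie in $\cK$. By connectedness they coincide, and Theorem \ref{rigid}(2) applies.
\end{proof}

\begin{proposition}\label{pseudo}
For every $\ep\le\ep_0$ there is $\delta>0$, independent of the flow, with the following property. Suppose $(x_0,\tau_0)$ is $\delta$-good and $B_{\tau_0}(x_0,\sqrt{\tau_0}/\delta)\subset X_U$. Then for every $\tau\le\tau_0$ and
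\[
x\in B_{\tau_0}(x_0,\sqrt{\tau_0}/\ep)\cup B_\tau(x_0,\sqrt{\tau_0}/\ep),
\]
the point $(x,\tau)$ is $\ep$-good and $x\in X_U$.
\end{proposition}

\begin{proof}
Rescale so that $\tau_0=1$. For large $D$, solve $\Box b=0$ with $b=\min\{d_1(x_0,\cdot),4D\}$ at $\tau=1$. Then $|\nabla b|\le1$. By interior estimates,
\begin{equation}\label{bt}
|\partial_tb|\le C_1\tau^{-1/2}\quad\text{wherever }\tau\le\tfrac12\text{ and }\bd(\cdot,\cK)\le\ep_0,
\end{equation}
with $C_1$ independent of $D$. Put $\Omega=\{(x,\tau):\tau\le1,\ b\le D(1+\sqrt\tau)\}$ and $B=B_1(x_0,5D)$.

Fix $D>2C_1$ and let $\delta$ be small, so that $B\subset X_U$. By (B), the points of $B\times[\tau_\delta,1]$ are $\ep$-good, where $\tau_\delta\to0$ as $\delta\to0$. For $\tau\in[\frac12,1]$, the function $b$ differs from its initial value by at most $C$ on $B$. The maximum principle then gives $b\ge4D-C$ off $B$. So these slices of $\Omega$ lie in $B$.

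Suppose $\Omega$ contains a point $(x,\tau_1)$ which is not $\ep$-good, and take $\tau_1$ maximal. Any point of $\Omega$ at time $\tau_1$ is a limit of points of $\Omega$ with $\tau>\tau_1$. This is clear if it is not a local minimum of $b(\cdot,\tau_1)$, and at a local minimum it follows from $\partial_tb=\Delta b\ge0$. Hence $\bd(\cdot,\cK)\le\ep$ on $\Omega\cap\{\tau\ge\tau_1\}$. By \eqref{bt}, backward worldlines from this set remain in $\Omega$ up to $\tau=\frac12$. In particular the set lies over $B$, and $\tau_1<\tau_\delta$. Moreover
\[
b(x,\tau)\le D(1+\sqrt\tau)-(D-2C_1)(\sqrt\tau-\sqrt{\tau_1}),\qquad\tau_1\le\tau\le\tfrac12 .
\]
Thus $\Omega$ contains the ball of radius $(D-2C_1)(\sqrt\tau-\sqrt{\tau_1})$ about $x$ at time $\tau$.

If this happened along a sequence with $D\to\infty$ and $\delta\to0$ sufficiently fast, the rescalings at $(x,\tau_1)$ would converge, for $\tau>1$, to a complete ancient flow with $\bd(\cdot,\cK)\le\ep$ everywhere. It is exact, because $\alpha$ vanishes on $X_U$. By Lemma \ref{gap} it belongs to $\cK$. By (B) the convergence extends to $\tau=1$. So $(x,\tau_1)$ is $\ep$-good far out in the sequence, a contradiction.

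Hence for large $D$ and small $\delta$, all of $\Omega$ is $\ep$-good and lies over $B$. By \eqref{bt}, $b\le1/\ep+C$ along the worldlines starting in $B_1(x_0,1/\ep)$, as long as they remain in $\Omega$. For $D$ large they never leave it, and $\Omega$ contains $B_\tau(x_0,1/\ep)$ as well.
\end{proof}

A different long time pseudolocality theorem, for almost self-similar flows, appears in \cite{HZ}.

The pairs $(Z,q)$, with $Z\in\cK\setminus\{S\}$ and $q$ a critical point of a soliton potential, form a compact set disjoint from $\cC$. Fix $\delta_0>0$ smaller than the distance between these two sets. A bounded gradient line accumulates at a critical point, so we obtain:
\begin{itemize}
\item[$(*)$] Let $Z\in\cK$ and $p\in Z$. Suppose that either for all $\tau\ge1$, or for all $\tau\le1$, the rescaled flow at $(p,\tau)$ is within $\delta_0$ of $\cC$ and $p$ stays at bounded rescaled distance from a minimum of $f$. Then $Z=S$.
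\end{itemize}
For $\tau\ge1$ the condition on the distance is automatic, since $p$ moves along $-\nabla f$.

\begin{proposition}\label{stable}
Let $x\in\pi^{-1}(y)$. There is $\delta_1>0$, independent of the flow, with the following property. If $\bd(\bX(x,\tau_0),\cC)<\delta_1$ and $B_{\tau_0}(x,\sqrt{\tau_0}/\delta_1)\subset X_U$, then $\bd(\bX(x,\tau),\cC)\to0$ as $\tau\to0$.
\end{proposition}

\begin{proof}
Take $\delta_1$ smaller than $\delta_0$ and than the constant of Proposition \ref{pseudo} for $\ep=\ep_0$. We claim that for small $\delta_1$ the distance stays below $\delta_0$. Otherwise take a sequence with $\delta_1\to0$, and rescale at the first time $\tau_1$ when the distance equals $\delta_0$. By (B), $\tau_1/\tau_0\to0$. By Proposition \ref{pseudo} and Lemma \ref{gap}, the limit is $(Z,p)$ with $Z\in\cK$. By $(*)$, $Z=S$, and by Lemma \ref{curve}, $p\in\Sigma$. So the distance at $\tau_1$ tends to $0$, a contradiction.

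The same reasoning now shows that, for a fixed flow, every limit of $\bX(x,\tau)$ as $\tau\to0$ lies in $\cC$.
\end{proof}

\section{Lower Bound of the Entropy}

No curvature bound is assumed in this section. The idea is that holomorphic sections cannot decay too fast, because products of them have integrable negative powers. On the other hand, the entropy limits the number of slowly decaying sections.

\begin{proposition}\label{entropy}
Suppose $\pi$ is toric at $y$ with model $S$. Then every kernel $\nu$ at a point of $\pi^{-1}(y)$ satisfies $W(\nu)\ge W(S)$.
\end{proposition}

\begin{proof}
Write $W=W(\nu)$ and fix a small $\delta>0$. Let $E\subset H^0(S,-mK_S)$ be a finite dimensional subspace with a fixed Hermitian norm $\|\cdot\|$. Let $|s|$ be the pointwise norm induced by $\omega_\tau$ on $X_U$. Put $\tau_j=(\frac m{m+1})^j$, and for large $j$ define Hermitian forms on $E$ by
\[
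H_j(s)=\int_{X_U}|s|^2e^{-mf}d\nu_{\tau_j}+\exp(-\tau_j^{-1/2})\|s\|^2 .
\]

\emph{Step 1.} There is $C_0$, independent of $m$ and $E$, such that for large $j$
\begin{equation}\label{sup}
|s|^2e^{-mf}\le C_0m^nH_j(s)\quad\text{on }X_U\text{ at time }\tau_{j+1}.
\end{equation}
Indeed, $\partial_t\log|s|^2=-mR$ and $\Delta\log|s|^2\ge-mR$. By (C3), the function
\[
G=|s|^2\exp\bigl(-(m+1)\tau f/\tau_j\bigr)
\]
satisfies $\Box G\le(m+1)n\,G/\tau_j$. The interval from $\tau_j$ to $\tau_{j+1}$ has length $\tau_j/(m+1)$, and at its end $G=|s|^2e^{-mf}$. On $\partial X_U$, (A) and (C2) give $G\le C(E)e^{-c/\tau_j}\|s\|^2$. The maximum principle and the heat kernel bound in (C2) now yield \eqref{sup}.

\emph{Step 2.} If $m\ge m(\delta)$, then for every $E$ and all large $j$,
\begin{equation}\label{trace}
\tr_{H_j}H_{j+1}\le(1+\delta)m^ne^W .
\end{equation}
Let $s_i$ be an $H_j$-orthonormal basis, and put $\beta=\sum|s_i|^2e^{-mf}$ at time $\tau_{j+1}$. The trace equals $\int_{X_U}\beta\,d\nu_{\tau_{j+1}}$ plus a term which tends to zero as $j\to\infty$. By \eqref{sup}, $\beta\le C_0m^n$.

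If the claim fails, there is a sequence of counterexamples with $m\to\infty$, in which $j$ may be taken as large as we please. Rescale by $\tau_j$ and apply (C4). On a compact subset of the regular part, the metric $|\cdot|^2e^{-(m+1)f}$ has curvature $m(\omega+o(1))$. The mean value inequality on balls of radius $A/\sqrt m$, with $A\to\infty$ slowly, gives the usual local bound for the Bergman function \cite{Be}:
\[
\sum|s_i|^2e^{-(m+1)f}\le(1+o(1))m^n\quad\text{at time }\tau_j .
\]
From $\tau_j$ to $\tau_{j+1}$ the left side is multiplied by
\[
\exp\Bigl(-\int\bigl(mR+(m+1)\partial_tf\bigr)dt\Bigr)=e^{-(f-W)+o(1)} .
\]
Hence $\beta\le(1+o(1))m^ne^W$ on the compact set. Its complement can be given arbitrarily small measure, and there $\beta\le C_0m^n$. This proves \eqref{trace}.

\emph{Step 3.} Let $s_u$, $u\in mQ\cap\Z^n$, be the monomial sections, so that $\operatorname{div}s_u=\sum_a(\langle v_a,u\rangle+m)D_a$. Let $E$ be spanned by those with $\langle\xi,u\rangle\le mD$. Give them weights $w_u$ proportional to $e^{-\langle\xi,u\rangle/m}$, with $\sum w_u=1$. By \eqref{wvol}, we can fix $D$ large and then $m\ge m(\delta)$ large so that
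\begin{gather}
-\sum w_u\log w_u\ge n\log m+n+W(S)-\delta,\label{shannon}\\
\text{all coefficients of }\ \frac{1-\delta}m\sum w_u\operatorname{div}s_u\ \text{ are less than }1.\label{klt}
\end{gather}

Fix $j_0$ large. For $k>j_0$, choose an $H_{j_0}$-orthonormal basis $e_1^k,\dots,e_N^k$ of $E$ which is $H_k$-orthogonal. Write $H_k(e_i^k)=e^{-(k-j_0)\lambda_i}$, ordered so that $\lambda_1\le\dots\le\lambda_N$; these numbers depend on $k$. Let $c_i(j)$ be the squared $H_j$-distance from $e_i^k$ to the span of $e_1^k,\dots,e_{i-1}^k$. The Gram--Schmidt process shows that $\sum_ic_i(j+1)/c_i(j)\le\tr_{H_j}H_{j+1}$. The geometric mean of $c_i(j+1)/c_i(j)$ over $j_0\le j<k$ is $e^{-\lambda_i}$. By the arithmetic-geometric mean inequality and \eqref{trace},
\begin{equation}\label{sum}
\sum e^{-\lambda_i}\le(1+\delta)m^ne^W .
\end{equation}

\emph{Step 4.} Pass to a subsequence $k\to\infty$ along which $e_i^k\to e_i$. Choose a one parameter subgroup of the complex torus which has distinct weights on the monomials of $E$, and use it to order them. By Gaussian elimination there are sections $\tilde e_i=e_i+\sum_{l>i}c_{il}e_l$ whose leading monomials $s_{u(i)}$ are distinct. Define $\tilde e_i^k$ from the $e_l^k$ with the same coefficients. Then $\tilde e_i^k\to\tilde e_i$, and $H_k(\tilde e_i^k)\le Ce^{-(k-j_0)\lambda_i}$.

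Put $\gamma_i=(1-\delta)w_{u(i)}/m$, and let $|\cdot|_0$ and $dV_0$ refer to the initial metric. By \eqref{klt}, $\prod|s_{u(i)}|_0^{-2\gamma_i}$ is locally integrable. The one parameter subgroup preserves the compact set $\Phi$ and degenerates each $\tilde e_i$, after scaling, to $s_{u(i)}$. By the semicontinuity theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DK}, $\prod|\tilde e_i|_0^{-2\gamma_i}$ is integrable near $\Phi$. The second part of the same theorem, applied with a slightly larger exponent allowed by \eqref{klt}, gives a neighbourhood $U'\subset U$ of $y$ such that
\[
\int_{X_{U'}}\prod|\tilde e_i^k|_0^{-2\gamma_i}dV_0\le C\quad\text{for large }k .
\]
Since $|s|^2=|s|_0^2(dV/dV_0)^m$ and $m\sum\gamma_i=1-\delta$, at every time we have
\begin{equation}\label{int}
\int_{X_{U'}}\prod|\tilde e_i^k|^{-2\gamma_i}dV=\int_{X_{U'}}\prod|\tilde e_i^k|_0^{-2\gamma_i}\Bigl(\frac{dV}{dV_0}\Bigr)^\delta dV_0\le C .
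\end{equation}

By (C1) and (C2), there is a constant $A$ such that $\{f\le A\}\cap X_{U'}$ has $\nu$-measure at least $\frac12$ at time $\tau_{k+1}$. Its volume is therefore at least $c\tau_{k+1}^n$. On this set \eqref{sup} gives $|\tilde e_i^k|^2\le Ce^{-(k-j_0)\lambda_i}$. Comparing with \eqref{int},
\[
(k-j_0)\sum\gamma_i\lambda_i\le nk\log(1+1/m)+C,
\]
with $C$ independent of $k$. So $\sum w_{u(i)}\lambda_i\le n/(1-\delta)+o(1)$ as $k\to\infty$. Finally, Jensen's inequality gives
\[
-\sum w_u\log w_u\le\sum w_{u(i)}\lambda_i+\log\sum e^{-\lambda_i}.
\]
Insert \eqref{shannon} and \eqref{sum}, and let $k\to\infty$ and then $\delta\to0$. We get $W(S)\le W$.
\end{proof}

\section{Bound of Riemannian Curvature at Toric Fibres}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $x\in\pi^{-1}(y)$, and identify $X_U$ with an open subset of $S\subset X'$.

\emph{Step 1. One flow with the right tangent flow.} Apply (A) on $X'$. On $X_U$, both limit classes have bounded potentials, and any two smooth representatives of $2\pi c_1$ coming from $X$ and $X'$ are curvatures of smooth metrics on the same line bundle. Hence
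\[
\omega'_\tau=\hat\omega_\tau+\ddb\psi_\tau\quad\text{on }X_U,\qquad|\psi_\tau|\le C .
\]
Let $z$ be a local embedding of $Y$ centred at $y$, and $\chi$ a cutoff function supported in $U$ and equal to $1$ near $y$. For small $c>0$, the function $\psi=c\,\pi^*(\chi\log|z|^2)$ satisfies $\frac12\theta+\ddb\psi\ge0$. So $\hat\omega_\tau+\ddb\psi>0$ for $\tau\le T/2$.

Take the regularized maximum of $\psi_\tau-C-2$ and $\psi$, and extend it by zero outside $X_U$. This defines a K\"ahler metric $\tilde\omega_\tau$ on $X$ in the class $[\omega_\tau]$. It equals $\omega'_\tau$ on a neighbourhood of $\pi^{-1}(y)$ which does not depend on $\tau$. By (A) on $X'$, the rescaled balls about $x$ of any fixed radius lie in this neighbourhood when $\tau$ is small. By \eqref{sym} and (B), for small $\tau_0$ the flow starting from $\tilde\omega_{\tau_0}$ satisfies the hypotheses of Proposition \ref{stable} at time $\tau_0/2$. Fix such a $\tau_0$.

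\emph{Step 2. Deformation of the initial metric.} For $\sigma\in[0,1]$, let $\omega^\sigma$ be the flow starting at $\tau_0$ from $(1-\sigma)\tilde\omega_{\tau_0}+\sigma\omega_{\tau_0}$. This is a compact family with limit class $\alpha$. By (A), the condition on balls in Propositions \ref{pseudo} and \ref{stable} holds for all small $\tau$, uniformly in $\sigma$. Put
\[
h_\sigma(\tau)=\bd(\bX^\sigma(x,\tau),\cC),\qquad\mathcal G=\{\sigma:\ h_\sigma(\tau)\to0\text{ as }\tau\to0\}.
\]
By Step 1, $0\in\mathcal G$. By Proposition \ref{stable} and continuous dependence on $\sigma$, the set $\mathcal G$ is open. We show that it is closed.

Suppose $\sigma_i\in\mathcal G$ and $\sigma_i\to\sigma_*\notin\mathcal G$. By Proposition \ref{stable}, $h_{\sigma_*}(\tau)\ge\delta_1$ for all small $\tau$. So the numbers
\[
\tau_i=\inf\{\tau:\ h_{\sigma_i}(\tau)\ge\delta_1/2\}>0
\]
tend to $0$, and $h_{\sigma_i}(\tau_i)=\delta_1/2$.

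Let $\nu^i$ be a kernel at $x$ obtained from the flow $\omega^{\sigma_i}$ alone, with Nash entropy $\cN_i$. The tangent flow of $\omega^{\sigma_i}$ at $x$ is $S$, so (C4) and (C5) give $W(\nu^i)=W(S)$. Hence $\cN_i\le W(S)$. Along a subsequence, $\nu^i$ converges to a kernel $\nu^*$ at $x$ for $\omega^{\sigma_*}$. For every $\lambda>0$ and every fixed $\tau$, monotonicity gives
\[
\liminf_{i\to\infty}\cN_i(\lambda\tau_i)\ge\lim_{i\to\infty}\cN_i(\tau)=\cN_*(\tau).
\]
As $\tau\to0$, the right side tends to $W(\nu^*)$, which is at least $W(S)$ by Proposition \ref{entropy}. Therefore $\cN_i(\lambda\tau_i)\to W(S)$ for every $\lambda$. By (C4), the rescalings by $\tau_i$ subconverge to a metric soliton $Z$.

By Proposition \ref{pseudo}, for rescaled times $\tau\le1$ the ball of radius $1/\ep_0$ about $x$ consists of $\ep_0$-good points. By (C5), the measure $\nu^i_\tau$ is centred within $C\sqrt\tau$ of $x$. Let $\tau\to0$ and use the self-similarity of $Z$. We see that $Z$ is smooth and complete, with $\bd(\cdot,\cK)\le\ep_0$ everywhere. So the convergence is smooth, and $Z\in\cK$ by Lemma \ref{gap}.

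Let $p\in Z$ be the limit of $x$. Since $h_{\sigma_i}\le\delta_1/2$ for $\tau\le\tau_i$, statement $(*)$ gives $Z=S$. Lemma \ref{curve} then gives $p\in\Sigma$. Thus $h_{\sigma_i}(\tau_i)\to0$, a contradiction. So $\mathcal G=[0,1]$. The case $\sigma=1$ is the given flow, and this proves (2).

\emph{Step 3. The curvature bound.} By (2) and Proposition \ref{pseudo}, every $x\in\pi^{-1}(y)$ has a neighbourhood whose points are $\ep_0$-good for all small $\tau$. Finitely many of these cover the fibre, and their union contains $X_{U'}$ for some neighbourhood $U'$ of $y$. This proves (1). If the base points lie over a smaller neighbourhood, (A) shows that the rescaled balls of any fixed radius eventually lie in $X_{U'}\cap X_U$. The limits are then exact and satisfy $\bd(\cdot,\cK)\le\ep_0$ everywhere. By Lemma \ref{gap} they belong to $\cK$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
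Since $Y$ is compact, it suffices to check that $\pi$ is toric at every point. If $X$ is toric, the nef class $\alpha$ defines a toric morphism $\pi$, and $-K_X$ is $\pi$-ample because $\alpha+2\pi\tau c_1(X)$ is K\"ahler. Let $y$ lie in an orbit of dimension $k$. Over the affine chart of that orbit, $X$ is $S_1\times(\C^*)^k$ for a toric Fano fibration $S_1$, and $\pi^{-1}(y)$ is the central fibre of $S_1$ times a point. So the model is $S_1\times\C^k$.

In case (2) the model is $\C^n$, or the product of $\C^{n-k}$ with the blowup of $\C^k$ at the origin. The shrinker is identified by uniqueness. In case (3) the model is the product of the fibre with a Euclidean space.
\end{proof}

\begin{remark}
Theorem \ref{main} also covers the standard flipping contractions, whose models are products of a Euclidean space with the total space of $\mathcal O(-1)^{\oplus l}\to\mathbb{CP}^k$, $l\le k$. On a surface, $\pi$ is toric at every point unless $Y$ is a point. So the theorem recovers the non-extinct cases of \cite{CHM,CCHZ,XZ2}.
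\end{remark}

\begin{remark}
By \cite{LTZ,MT}, some hypothesis on the germ of $\pi$ is necessary for the Type~I bound. We do not prove the conjecture of \cite{SZ,JS2} for non-toric germs, where the vanishing \eqref{bott} can fail. In Theorem \ref{main}(2) the shrinker is unique and the limit of the base point lies in $\Sigma$, but we do not claim that this marked point is unique.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{B1} R. Bamler, Entropy and heat kernel bounds on a Ricci flow background, arXiv:2008.07093.
\bibitem{B2} R. Bamler, Compactness theory of the space of super Ricci flows, Invent. Math. 233 (2023).
\bibitem{B3} R. Bamler, Structure theory of non-collapsed limits of Ricci flows, arXiv:2009.03243.
\bibitem{Be} R. Berman, Bergman kernels and local holomorphic Morse inequalities, Math. Z. 248 (2004).
\bibitem{BB} F. Bien, M. Brion, Automorphisms and local rigidity of regular varieties, Compositio Math. 104 (1996).
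\bibitem{BJ} H. Blum, M. Jonsson, Thresholds, valuations, and K-stability, Adv. Math. 365 (2020).
\bibitem{Br} S. Brendle, Ancient solutions to the Ricci flow in dimension 3, Acta Math. 225 (2020).
\bibitem{CCT} J. Cheeger, T. Colding, G. Tian, On the singularities of spaces with bounded Ricci curvature, Geom. Funct. Anal. 12 (2002).
\bibitem{Ch} B.-L. Chen, Strong uniqueness of the Ricci flow, J. Differential Geom. 82 (2009).
\bibitem{CZ} B.-L. Chen, X.-P. Zhu, Uniqueness of the Ricci flow on complete noncompact manifolds, J. Differential Geom. 74 (2006).
\bibitem{CHL} L. Chen, M. Hallgren, L. Lavoyer, K\"ahler-Ricci tangent flows in the analytic minimal model program, arXiv:2608.19152.
\bibitem{CLW} X. Chen, C. LeBrun, B. Weber, On conformally K\"ahler, Einstein manifolds, J. Amer. Math. Soc. 21 (2008).
\bibitem{CSW} X. Chen, S. Sun, B. Wang, K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability, Geom. Topol. 22 (2018).
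\bibitem{CW} X. Chen, B. Wang, K\"ahler Ricci flow on Fano surfaces (I), arXiv preprint, October 2007.
\bibitem{Ci} C. Cifarelli, Uniqueness of shrinking gradient K\"ahler-Ricci solitons on non-compact toric manifolds, J. London Math. Soc. 106 (2022); arXiv:2010.00166.
\bibitem{CCHZ} C. Cifarelli, R. Conlon, M. Hallgren, J. Zhang, Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I, arXiv:2609.16733.
\bibitem{CHTX} T. Collins, G. Huang, F. Tong, Y. Xu, Shrinking K\"ahler-Ricci solitons on toric Fano fibrations, arXiv:2609.24884.
\bibitem{CHM} R. Conlon, M. Hallgren, Z. Ma, Non-collapsed finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I, arXiv:2502.19804.
\bibitem{DK} J.-P. Demailly, J. Koll\'ar, Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
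\bibitem{DSz} R. Dervan, G. Sz\'ekelyhidi, The K\"ahler-Ricci flow and optimal degenerations, J. Differential Geom. 116 (2020).
\bibitem{DS} S. Donaldson, S. Sun, Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II, J. Differential Geom. 107 (2017).
\bibitem{FIK} M. Feldman, T. Ilmanen, D. Knopf, Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons, J. Differential Geom. 65 (2003).
\bibitem{FT} F. T.-H. Fong, H. Tran, Singularity models of finite-time K\"ahler-Ricci flows, arXiv:2609.03332.
\bibitem{Fuj} O. Fujino, Multiplication maps and vanishing theorems for toric varieties, Math. Z. 257 (2007).
\bibitem{Fut} A. Futaki, K\"ahler-Einstein metrics and integral invariants, Lecture Notes in Math. 1314, Springer, 1988.
\bibitem{HX} C. Hacon, L. Xie, On the K\"ahler MMP and the transcendental base-point-free theorem, arXiv:2607.24986.
\bibitem{HZ} M. Hallgren, J. Zhang, Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations, arXiv:2605.25213.
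\bibitem{JS0} W. Jian, J. Song, Finite-time singularities of the K\"ahler-Ricci flow on Fano bundles II, arXiv:2609.20513.
\bibitem{JS1} W. Jian, J. Song, Type I estimates for the K\"ahler-Ricci flow I, arXiv:2609.39620.
\bibitem{JS2} W. Jian, J. Song, Type I estimates for the K\"ahler-Ricci flow II, arXiv:2610.22941.
\bibitem{JST} W. Jian, J. Song, G. Tian, Finite time singularities of the K\"ahler-Ricci flow, arXiv:2310.07945.
\bibitem{Le} E. Lerman, Contact toric manifolds, J. Symplectic Geom. 1 (2003).
\bibitem{LTZ} Y. Li, G. Tian, X. Zhu, Singular limits of K\"ahler-Ricci flow on Fano $G$-manifolds, Amer. J. Math. 146 (2024).
\bibitem{MSY} D. Martelli, J. Sparks, S.-T. Yau, The geometric dual of $a$-maximisation for toric Sasaki-Einstein manifolds, Comm. Math. Phys. 268 (2006).
\bibitem{MT} M. Miao, G. Tian, A note on K\"ahler-Ricci flow on Fano threefolds, arXiv:2210.15263.
\bibitem{Na} A. Naber, Noncompact shrinking four solitons with nonnegative curvature, J. Reine Angew. Math. 645 (2010).
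\bibitem{P} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.
\bibitem{SZ} S. Sun, J. Zhang, K\"ahler-Ricci shrinkers and Fano fibrations, arXiv:2410.09661.
\bibitem{TZZZ} G. Tian, S. Zhang, Z. Zhang, X. Zhu, Perelman's entropy and K\"ahler-Ricci flow on a Fano manifold, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{TZh} G. Tian, Z. Zhang, On the K\"ahler-Ricci flow on projective manifolds of general type, Chinese Ann. Math. Ser. B 27 (2006).
\bibitem{TZ1} G. Tian, X. Zhu, Uniqueness of K\"ahler-Ricci solitons, Acta Math. 184 (2000).
\bibitem{TZ2} G. Tian, X. Zhu, Convergence of the K\"ahler-Ricci flow on Fano manifolds, J. Reine Angew. Math. 678 (2013).
\bibitem{XZ1} T. Xu, Z. Zhang, Finite time Type I singularities of the K\"ahler Ricci flow, arXiv:2608.17458.
\bibitem{XZ2} T. Xu, Z. Zhang, Collapsed finite time singularities of the K\"ahler-Ricci flow on complex surfaces are of Type I, arXiv:2609.18834.
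\bibitem{Zhu} X. Zhu, K\"ahler-Ricci flow on a toric manifold with positive first Chern class, arXiv:math/0703486.
\end{thebibliography}

\end{document}
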